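# The Griffiths group of every Calabi–Yau threefold has infinite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective threefold of Kodaira dimension zero with a nonzero 3-form, over an algebraically closed field of characteristic zero. We prove that the Griffiths group of $X$ has infinite rank. There is no genericity hypothesis: the theorem covers every abelian threefold and every Calabi–Yau threefold, including rigid ones and those defined over $\overline{\mathbb Q}$.

## 1. Introduction

For a smooth projective variety $X$ over an algebraically closed field, let $\mathrm{Griff}^j(X)$ be the group of homologically trivial codimension $j$ cycles modulo algebraic equivalence. Put $\mathrm{Gr}(X)=\mathrm{Griff}^2(X)\otimes\mathbb Q$.

### Previous results

For threefolds with trivial canonical bundle, the known results are of two kinds.

*Very general members of families.* Griffiths showed that $\mathrm{Gr}(X)\ne0$ for a very general quintic, and Clemens [C1] showed that it is infinite-dimensional. Nori [No] proved infinite-dimensionality for a very general abelian threefold; Totaro [T1] proved a version modulo every prime. The most general result is due to Voisin [V1]: $\mathrm{Gr}(X)$ is infinite-dimensional for a very general deformation of any non-rigid Calabi–Yau threefold. These proofs vary $X$ and discard countably many subvarieties of moduli. They do not apply to rigid threefolds or to threefolds over $\overline{\mathbb Q}$.

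*Threefolds with special cycles.* Over $\overline{\mathbb Q}$, Schoen treated certain elliptic modular threefolds [S1] and the cube of the Fermat cubic curve ([S2]; see also Scavia [Sc]). Most recently, Shnidman and Sweeting [SS, Theorem C] proved that $\mathrm{Gr}(E^3_{\overline{\mathbb Q}})$ is infinite-dimensional for $E: y^2=x(x-1)(x-1+t)$ and a density one set of $t\in\mathbb Q$.

To my knowledge, even $\mathrm{Gr}(X)\neq0$ was open for an arbitrary smooth quintic, an arbitrary abelian threefold, and an arbitrary rigid Calabi–Yau threefold.

### New results

**Theorem 1.** *Let $X$ be a smooth projective threefold over an algebraically closed field of characteristic zero. Suppose that $X$ has Kodaira dimension zero and $H^0(X,\Omega^3_X)\neq0$. Then $\mathrm{Gr}(X)$ is infinite-dimensional.*

We deduce this from an arithmetic statement.

**Theorem 2.** *Let $X$ be such a threefold, defined over a finitely generated field $k_0$. For infinitely many primes $p$ there is an embedding $k_0\hookrightarrow\mathbb Q_p$ with the following property. Let $K/\mathbb Q_p$ be the unramified quadratic extension, with nontrivial automorphism $\sigma$. Then there is a homologically trivial 1-cycle $Z$ on $X_K$ such that*
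$$[Z]\neq0\quad\text{and}\quad[\sigma Z]=-[Z]\qquad\text{in }\mathrm{Gr}(X_{\overline{\mathbb Q}_p}).$$

*Proof that Theorem 2 implies Theorem 1.* Suppose that $\mathrm{Gr}(X)$ is finite-dimensional. Choose $k_0$ so that $X$ and a spanning set of cycles are defined over $k_0$. Griffiths groups are unchanged by extension of algebraically closed fields. So for every embedding $k_0\hookrightarrow\mathbb Q_p$, the space $\mathrm{Gr}(X_{\overline{\mathbb Q}_p})$ is spanned by cycles defined over $\mathbb Q_p$. The Galois group of $\mathbb Q_p$ then acts trivially on it, contradicting Theorem 2. ∎

**Corollary 3.** *If a smooth projective variety $X'$ of dimension $r$ has a surjective morphism $f$ to such an $X$, then $\mathrm{Griff}^j(X')$ has infinite rank for $2\le j\le r-1$. This applies to every product of at least three elliptic curves.*

*Proof.* For an ample class $h$, the map $z\mapsto h^{j-2}f^*z$ is injective on $\mathrm{Gr}(X)$, because $f_*(h^{r-3}f^*z)$ is a positive multiple of $z$. ∎

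We make no claim about Griffiths groups modulo primes or about the complex Abel–Jacobi map.

### Method

The starting point is the degeneration argument of Clemens [C1], as used by Li [Li, §§4–5]. There, a curve through a node deforms only after the quadratic base change $F_0+r^2F=0$. A local Abel–Jacobi invariant then separates it from the cycles that exist without base change.

Our threefold cannot move. We therefore put the nodes on a surface inside $X$, consider surfaces $f_0+t^2g=0$, and take $t$ to be $p$-adic. The deck transformation $t\mapsto-t$ becomes $\sigma$. There are three steps.

1. We choose a surface with more nodes than the dimension of its linear system. The $i$-th node gives a potential $W_i$, the integral of the 3-form over a thimble. It is odd in $t$.
2. Using the excess of nodes, we find an integral combination $\sum a_iW_i$ with a $p$-adic critical point at which $\sigma t=-t$ and the critical value is nonzero.
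3. At that point the corresponding combination of vanishing cycles is algebraic. The nonzero critical value obstructs its algebraic triviality in $X$.

Several ingredients come from elsewhere. The use of Noether–Lefschetz points to produce cycles is Voisin's [V1, V2]. Their description as critical points appears in Clemens [C2]. Maulik and Poonen [MP] studied $p$-adic Noether–Lefschetz loci through the theorem of Berthelot and Ogus. Separating cycles by Galois actions goes back to Schoen and Nori.

## 2. Surfaces in $X$ and their monodromy

In proving Theorem 2 we may enlarge $k_0$, and we embed it in $\mathbb C$. In §§2–3 we work over $\mathbb C$ and suppress Tate twists.

The threefold $X$ has a minimal model $Y$ with trivial canonical bundle and terminal, hence isolated, singularities [T2, proof of Lemma 2.1]. By weak factorization and the blow-up formula, $\mathrm{Gr}$ is a birational invariant, through correspondences that we may assume are defined over $k_0$. So we may assume that $X\to Y$ is a resolution which is an isomorphism over $Y_{\rm reg}$. If $X$ has trivial canonical bundle, take $Y=X$.

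Fix $0\neq\Omega\in H^0(X,\Omega_X^3)$. It has no zeros on $Y_{\rm reg}$. Let $\mathcal O_Y(1)$ be very ample, and put
$$L=\mathcal O_Y(d),\qquad n=\dim|L|.$$
Let $U\subset|L|$ parametrize the smooth surfaces contained in $Y_{\rm reg}$. We regard them as surfaces in $X$.

Let $S=\{f=0\}$ correspond to $s\in U$. A tangent vector $\xi\in T_sU=H^0(Y,L)/\mathbb Cf$, represented by $h$, gives a 2-form
$$\omega_\xi=\operatorname{Res}_S(h\Omega/f).$$
The map $\xi\mapsto\omega_\xi$ is injective.

Write $\langle\ ,\ \rangle$ for the intersection form on $H^2(S)$. By the Hodge–Riemann relations, it is nondegenerate on any sub-Hodge structure containing an ample class. So if $I_0$ is the image of $H^2(X)$, then $H^2(S)=I_0\oplus I_0^\perp$.

The space $I_0^\perp$ is the kernel of the Gysin map. Its $(2,0)$-part is the kernel of $H^0(\Omega_S^2)\to H^1(\Omega^3_X)$, which by the residue sequence consists of the $\omega_\xi$. Hence
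$$F^2H^2(S)=\{\omega_\xi\}\oplus H^0(X,\Omega_X^2)|_S.\tag{2.1}$$

For $\lambda\in F^1H^2(S)$, define a bilinear form on $T_sU$ by
$$q_\lambda(\xi,\eta)=\langle\lambda,\nabla_\eta\omega_\xi\rangle,$$
where $\nabla$ is the Gauss–Manin connection. Since $\langle F^1,F^2\rangle=0$, it does not matter how $\omega_\xi$ is extended to a local section of $F^2$.

**Theorem A** (Voisin [V2], Höring–Voisin [HV]; in this generality Totaro [T2, proof of Proposition 5.3]). *For arbitrarily large $d$ there exist $s\in U$ and $\lambda\in H^{1,1}(S_s)$ such that $q_\lambda$ is nondegenerate.*

The statement proved in [T2] is that, for general $s$ and $\lambda$, the map $\xi\mapsto\overline\nabla_\xi\lambda$ from $H^0(Y,L)/\mathbb Cf$ to the dual of $\{\omega_\xi\}$ is onto. Up to sign, this map is $q_\lambda$.

We fix such a $d$, large enough for the proofs of Lemmas 2.1 and 3.1.

Let $P\subset|L|$ parametrize the surfaces that miss $\operatorname{Sing}Y$. Then $P\setminus U$ is an irreducible hypersurface. Let $\Delta$ be its dense smooth open subset of surfaces whose only singularity is one node. A *vanishing cycle* in $H^2(S)$ is the transport, along any path in $U$, of the vanishing cycle of a point of $\Delta$. Let $V\subset H^2(S,\mathbb Q)$ be the span of the vanishing cycles.

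**Lemma 2.1.** *The spaces $V$ form a subvariation of Hodge structure on which the intersection form is nondegenerate, and $V^{2,0}=\{\omega_\xi\}$. The image of $\pi_1(U)$ is Zariski dense in $O(V_{\mathbb C})$.*

*Proof.* This is classical for smooth $Y$; the following argument allows singular points. Let $\Gamma$ be the kernel of $\pi_1(U)\to\pi_1(P)$. It is generated by meridians of $\Delta$, which act by the reflections in the vanishing cycles.

*The vanishing cycles form one $\Gamma$-orbit.* Fix $x\in Y_{\rm reg}$, and let $\Pi\subset|L|$ be the linear system of surfaces singular at $x$. For large $d$, the general member of $\Pi$ lies in $\Delta$, and the hyperplanes forming $|L|\setminus P$ restrict to linearly independent hyperplanes of $\Pi$. Hence $\pi_1(P)$ is abelian and $\pi_1(\Delta)\to\pi_1(P)$ is onto.

Given two paths from the base point to points near $\Delta$, we can therefore join their endpoints by a path running along $\Delta$ so that the resulting loop lies in $\Gamma$. This loop carries one vanishing cycle to the other up to sign, and a reflection changes the sign.

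*Identification of $V$.* Let $I\supset I_0$ be the space of classes with finite $\pi_1(U)$-orbit. By the theorem of the fixed part [D1, §4.1], $I$ is a subvariation whose Hodge decomposition is flat. It contains an ample class, so $H^2(S)=I\oplus I^\perp$.

If $\omega_\xi\in I_{\mathbb C}$, then $\omega_\xi$ extends to a flat section of $F^2$, so $q_\lambda(\xi,\cdot)=0$ for all $\lambda$. At the point $s$ of Theorem A this forces $\xi=0$. Thus $I\cap I_0^\perp$ has no $(2,0)$-part, and
$$(I^\perp)^{2,0}=\{\omega_\xi\}\ne0.$$

The group $\Gamma$ acts trivially on $V^\perp$, so the monodromy of $V^\perp$ is abelian. The identity component of the algebraic monodromy group is semisimple [D1, 4.2.9], so the monodromy of $V^\perp$ is finite. Hence $V^\perp\subset I$, that is, $I^\perp\subset V$.

The reflection in a vanishing cycle preserves $I$ and $I^\perp$, so the vanishing cycle lies in one of them. Since the vanishing cycles form one orbit, $V\subset I$ or $V\subset I^\perp$. The first is impossible because $0\neq I^\perp\subset V$. Hence $V=I^\perp$.

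*Density.* Deligne's lemma [D2, 4.4.2] says that a group generated by the reflections in a single orbit of vectors spanning a nondegenerate quadratic space is finite or Zariski dense in the orthogonal group. If $\Gamma$ had finite image, there would be finitely many vanishing cycles, and they would lie in $I$. So its image is dense. ∎

## 3. The potentials

### A surface with many nodes

**Lemma 3.1.** *For large $d$ there is a surface $S_0\in P$ whose singularities are $m\ge n+1$ nodes.*

*Proof.* We use Chmutov's construction. Let $\tau_d$ be the Chebyshev polynomial of degree $d$. Its critical points are simple. It takes the value $-1$ at $\lfloor d/2\rfloor$ of them and $+1$ at the other $\lfloor(d-1)/2\rfloor$.

The surface $\Sigma\subset\mathbb P^3$ with affine equation
$$\tau_d(x_1)+\tau_d(x_2)+\tau_d(x_3)+1=0$$
is smooth at infinity. Its singularities are $3\lfloor d/2\rfloor^2\lfloor(d-1)/2\rfloor$ nodes.

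Choose a finite linear projection $\phi:Y\to\mathbb P^3$, of degree $e=\mathcal O_Y(1)^3$. Replace $\Sigma$ by a general $\mathrm{PGL}_4$-translate. Then $\Sigma$ misses $\phi(\operatorname{Sing}Y)$, and $\phi$ is étale over its nodes. By Kleiman's transversality theorem, $\phi$ is transverse to its smooth locus.

So $S_0=\phi^{-1}\Sigma$ has only nodes, and
$$m=\tfrac38ed^3+O(d^2),\qquad n+1=\tfrac16ed^3+O(d^2).\qquad∎$$

### The double cover

Let $f_0$ be an equation of $S_0$, with nodes $x_1,\dots,x_m$. Choose a basis $f_0,g_1,\dots,g_n$ of $H^0(Y,L)$ with $g_1(x_i)\ne0$ for all $i$. For $z=(t,y)=(t,y_2,\dots,y_n)\in\mathbb A^n$ put
$$f_z=f_0+t^2g_y,\qquad g_y=g_1+\sum_{j\ge2}y_jg_j.$$
The map $\rho:\mathbb A^n\to|L|$, $z\mapsto[f_z]$, is étale where $t\neq0$. It is invariant under $\iota(t,y)=(-t,y)$.

By the Morse lemma with parameters, $f_0/g_y=v_1v_2-v_3^2$ in suitable étale coordinates near $(x_i,y=0)$. There the family $f_z=0$ has equation
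$$v_1v_2=(v_3-t)(v_3+t).$$
Blowing up the ideal $(v_1,v_3-t)$ makes the family smooth and changes nothing outside the locus $v=t=0$. These local modifications glue to the simultaneous resolution of Atiyah [At]; see also [Ar].

We obtain an étale neighbourhood $(B,o)$ of $0\in\mathbb A^n$, a smooth proper algebraic space $T\to B$, and a morphism $T\to X\times B$ with the following properties.

- If $t(b)\neq0$, then $\rho(b)\in U$ and $T_b=S_{\rho(b)}$.
- $T_o$ is the blow-up of $S_0$ at its nodes. Its exceptional curves $E_i\cong\mathbb P^1$ have $E_i^2=-2$ and are contracted to the points $x_i$.

Near $o$, let $\delta_i$ be the flat section of $H^2(T_b)$ with $\delta_i(o)=[E_i]$. It is orthogonal to the image of $H^2(X)$, since $E_i$ is contracted. For $t\ne0$ it is the vanishing cycle of $x_i$, so it lies in $V$.

A path from $b$ to $\iota b$ on which $t$ makes a half turn projects to a loop in $U$. The monodromy of this loop is the product of the reflections in the mutually orthogonal $\delta_j$. Therefore
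$$\delta_i(\iota b)=-\delta_i(b)\quad\text{in }H^2(S_{\rho(b)}).\tag{3.1}$$

### Definition of the potentials

For a morphism $T'\to X$ and any of our cohomology theories, $H^j(X,T')$ denotes the cohomology of the mapping fibre of $R\Gamma(X)\to R\Gamma(T')$. There is an exact sequence
$$H^2(X)\to H^2(T')\xrightarrow{\ \partial\ }H^3(X,T')\to H^3(X)\to H^3(T').$$

The spaces $H^3_{\rm dR}(X,T_b)$ form an algebraic vector bundle $\mathcal H$ on $B$, with Gauss–Manin connection and Hodge filtration. A surface has no 3-forms, so $F^3\mathcal H_b=H^0(X,\Omega_X^3)$. Thus $\Omega$ defines an algebraic section $\widetilde\Omega$ of $F^3\mathcal H$.

Restriction from $(T_o\to X)$ to $(E_i\to\{x_i\})$ gives a functional
$$e_i:H^3(X,T_o)\to H^3(\{x_i\},E_i)=H^2(E_i)=\mathbb C.$$
Extend it to a flat section of $\mathcal H^\vee$ near $o$. Then
$$e_i\circ\partial=\langle\delta_i,\cdot\rangle,\tag{3.2}$$
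since both sides are flat and they agree at $o$.

Define
$$W_i=e_i(\widetilde\Omega).$$
For $a=(a_1,\dots,a_m)$ we write $W_a=\sum a_iW_i$, and likewise $\delta_a$ and $e_a$.

**Lemma 3.2.** *Where $t\neq0$ we have*
$$dW_i(\xi)=\pm\langle\delta_i,\omega_{\rho_*\xi}\rangle,\tag{3.3}$$
*with a sign depending only on conventions. Moreover $W_i(-t,y)=-W_i(t,y)$.*

*Proof.* The functional $e_i$ is integration over a continuously varying 3-chain in $X$ whose boundary lies on $S_{\rho(b)}$ and represents $\delta_i$. Let $v$ be the $(1,0)$-part of the velocity of the boundary in the direction $\xi$. Since $\Omega$ is closed, the derivative of the integral is the integral of the contraction $v\lrcorner\,\Omega$ over the boundary.

We have $df(v)=-\xi f$, and hence
$$(v\lrcorner\,\Omega)|_S=df(v)\operatorname{Res}(\Omega/f)=-\omega_{\rho_*\xi}.$$
This proves (3.3).

By (3.1) and (3.3), the function $W_i+\iota^*W_i$ is constant. Finally $W_i(o)=0$, because $F^3H^2(E_i)=0$. ∎

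Let $c_1(z),\dots,c_{n+1}(z)$ be the signed maximal minors of the $n\times(n+1)$ Jacobian matrix of $W_1,\dots,W_{n+1}$. Then $\sum c_i\,dW_i=0$ identically. Put
$$J(z)=\det\Big(\sum_{i=1}^{n+1}c_i(z)\frac{\partial^2W_i}{\partial z_j\partial z_l}(z)\Big)_{j,l}.\tag{3.4}$$

**Proposition 3.3.** *The function $J$ is not identically zero.*

*Proof.* Choose a small ball near $o$ on which $t\ne0$. Using $\rho$, identify it with an open subset of the universal cover $\widetilde U$. Trivialize $V$ on $\widetilde U$, and let $\Lambda\subset V_{\mathbb C}$ be spanned by $\delta_1,\dots,\delta_{n+1}$. Since $\langle\delta_i,\delta_j\rangle$ is $-2$ for $i=j$ and $0$ otherwise, $\Lambda$ is nondegenerate of dimension $n+1$.

By Lemma 2.1, the space $F^1_s=F^1V_{s,\mathbb C}$ is the annihilator of the $\omega_\xi$ and has codimension $n$. Call an $(n+1)$-dimensional subspace $\Lambda'\subset V_{\mathbb C}$ *good at* $s\in\widetilde U$ if $\Lambda'\cap F^1_s$ is a line $\mathbb C\lambda$ with $q_\lambda$ nondegenerate.

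In local coordinates on $\widetilde U$, form the signed maximal minors $c_i$ of the matrix $(\langle\delta_i,\omega_{\partial_j}\rangle)$, and put $\lambda=\sum c_i\delta_i\in F^1$. Then $\Lambda$ is good exactly where the holomorphic function $\det q_\lambda$ is nonzero. On our ball this function is $\pm J$, by (3.3) and its derivative. Since $\widetilde U$ is connected, it suffices to show that $\Lambda$ is good at one point of $\widetilde U$.

Take $s$ and $\lambda$ from Theorem A. Projecting $\lambda$ orthogonally to $V_{\mathbb C}$ does not change $q_\lambda$, so assume $\lambda\in V_{\mathbb C}$. The sum of $\mathbb C\lambda$ and a complement of $F^1_s$ is good at $s$. So the subspaces good at $s$ form a nonempty Zariski open subset of the Grassmannian.

By Witt's theorem, the $O(V_{\mathbb C})$-orbit of $\Lambda$ consists of all nondegenerate $(n+1)$-dimensional subspaces, and so it is dense. By Lemma 2.1 the $\pi_1(U)$-orbit of $\Lambda$ is Zariski dense as well. Thus some monodromy translate of $\Lambda$ is good at $s$. Equivalently, $\Lambda$ is good at some deck translate of $s$. ∎

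## 4. Passing to a $p$-adic field

Choose a finitely generated ring $R\subset\mathbb C$, with fraction field $k\supset k_0$, over which all the algebraic data above are defined. After localizing $R$ we may assume:

- $X$ is smooth and projective over $R$;
- $B\to\mathbb A^n_R$ is étale, $o\in B(R)$, and $T\to B$ is smooth and proper;
- $L$ is ample on $S_0$, and $T_o$ is the blow-up of $S_0$ along disjoint sections $x_i$, with exceptional curves $E_i\cong\mathbb P^1_R$.

The Gauss–Manin connections and the initial values $\delta_i(o)$, $e_i(o)$ are defined over $k$. Hence the Taylor series of $\delta_i$, $e_i$ and $W_i$ at $o$ have coefficients in $k$. The identities (3.1)–(3.3) hold over $k[[z]][1/t]$, since this can be checked over $\mathbb C$. Each $W_i$ is odd in $t$, and $J\neq0$ in $k[[z]]$.

By Cassels' embedding theorem [Ca], for infinitely many primes $p$ there is an embedding $k\hookrightarrow\mathbb Q_p$ carrying $R$ into $\mathbb Z_p$. Fix one with $p\geq5$. Let $K/\mathbb Q_p$ be the unramified quadratic extension. A bar over a scheme denotes its reduction modulo $p$.

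We use the following theorems. In each, $\mathcal T$ and $\mathcal X$ are smooth proper schemes, or formal schemes, over $\mathcal O_K$, and $\mathcal T\to\mathcal X$ is a morphism.

**Theorem B** ([Be, Chapter V], [BO, §2]). *There are functorial isomorphisms*
$$H^j_{\rm dR}(\mathcal X_K,\mathcal T_K)\cong H^j_{\rm cris}(\overline{\mathcal X},\overline{\mathcal T})[1/p],$$
*and similarly for absolute cohomology. Suppose the morphism varies in a family over a smooth base. At sufficiently close $\mathcal O_K$-points, the resulting identification of de Rham cohomologies is parallel transport for the Gauss–Manin connection, and is given by its convergent Taylor series.*

The comparison is constructed functorially on the complexes $R\Gamma$, so it applies to mapping fibres as stated.

**Theorem C** (Berthelot–Ogus [BO, Theorem 3.8]). *If the crystalline Chern class of a line bundle on $\overline{\mathcal T}$ lies in $F^1H^2_{\rm dR}(\mathcal T_K)$, then some $p^r$-th power of the bundle lifts to the formal completion of $\mathcal T$. The de Rham Chern class of a lift corresponds to the crystalline Chern class of its reduction.*

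**Theorem D** (crystalline comparison). *Suppose $\mathcal T$ and $\mathcal X$ are projective. Then $H^j_{\text{ét}}(\mathcal X_{\overline K},\mathcal T_{\overline K};\mathbb Q_p)$ is crystalline. Its filtered $\varphi$-module is the space in Theorem B, with the crystalline Frobenius and the Hodge filtration. The comparison is compatible with the long exact sequence and, on absolute cohomology, with cup products, traces and cycle classes.*

This is the comparison theorem for smooth projective finite simplicial schemes [Ni, §3], applied to the mapping cone of $\mathcal T\to\mathcal X$. See also [Bei].

Since $B$ is étale over $\mathbb A^n$, the coordinates $z$ identify the points of $B(\mathcal O_K)$ congruent to $o$ modulo $p^N$ with
$$\mathbb D=(p^N\mathcal O_K)^n.$$
Take $N$ large. By Theorem B, the series $\delta_i$, $e_i$ and $W_i$ converge on $\mathbb D$. So (3.1)–(3.3) hold at all points of $\mathbb D$ with $t\ne0$.

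For every $b\in\mathbb D$, the morphism $T_b\to X$ has the same reduction $\overline T\to\overline X$. Theorem B therefore gives:

**(a)** $\delta_i(b)$ is the crystalline class of $\overline E_i$.

**(b)** $e_i(b)$ is the restriction map
$$H^3_{\rm cris}(\overline X,\overline T)[1/p]\to H^2_{\rm cris}(\overline E_i)[1/p]=K(-1).$$
In particular, $e_i(b)$ commutes with Frobenius.

## 5. Critical points give nontrivial cycles

**Proposition 5.1.** *Let $a\in\mathbb Z_{>0}^m$ and $b\in\mathbb D$ satisfy $t(b)\neq0$ and $dW_a(b)=0$. Let $S=S_{\rho(b)}\subset X_K$.*

1. *There is a divisor $Z$ on $S$ whose de Rham class is a positive integer multiple of $\delta_a(b)$, and which is homologically trivial on $X$.*
2. *If $W_a(b)\ne0$, then $[Z]\neq0$ in $\mathrm{Gr}(X_{\overline K})$.*

The hypotheses are unchanged when $a$ is multiplied by a positive integer. We do this freely.

*Proof of (1).* Since $\rho$ is étale at $b$ over $K$, (3.3) shows that $\delta_a(b)$ is orthogonal to every $\omega_\xi$. It is also orthogonal to the image of $H^2(X)$. The decomposition (2.1) holds over any field of characteristic zero, by the Lefschetz principle. Hence
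$$\delta_a(b)\in(F^2)^\perp=F^1.$$

By (a) and Theorem C, after scaling $a$, the bundle $\mathcal O(-\sum a_i\overline E_i)$ lifts to a line bundle $M$ on the formal completion of $T_b$. It has degree $2a_i>0$ on $\overline E_i$, so $M\otimes L^r$ is ample on $\overline T$ for large $r$. By Grothendieck's existence theorem, which holds for proper algebraic spaces, $M$ is algebraic and $T_b$ is a smooth *projective* $\mathcal O_K$-scheme.

Let $Z$ be a divisor of $M^{-1}$ on the generic fibre $S$. Its class is $\delta_a(b)$. This class is orthogonal to $H^2(X)$, so its image in $H^4_{\rm dR}(X_K)$ is zero. After one more scaling, $Z$ is homologically trivial. ∎

*Proof of (2).* Suppose $[Z]=0$. We will show that $W_a(b)=0$.

After scaling $a$ and $Z$, there is a finite extension $K'/K$ such that
$$Z=\Theta_*(c)\quad\text{in }\mathrm{CH}^2(X_{K'}).$$
Here $c$ is a degree zero divisor on a smooth projective geometrically connected curve $C/K'$, and $\Theta\in\mathrm{CH}^2(C\times X)$. Below, $H^j$ denotes geometric étale cohomology with $\mathbb Q_p$-coefficients, as a representation of $G_{K'}=\mathrm{Gal}(\overline K/K')$.

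**Step 1: a Galois-equivariant functional.** Let
$$A_0=\ker\big(H^3(X)\longrightarrow H^3(S)\oplus H^1(C)(-1)\big),$$
where the map is given by restriction and $\Theta^*$. Let $A\subset H^3(X,S)$ be the preimage of $A_0$. There is an exact sequence
$$0\to H^2(S)/H^2(X)\xrightarrow{\ \partial\ }A\to A_0\to0.\tag{5.1}$$

The étale Abel–Jacobi class of $Z$ lies in
$$H^1\big(G_{K'},H^3(X)(2)\big)=\operatorname{Ext}^1_{G_{K'}}\big(H^3(X),\mathbb Q_p(-1)\big).$$
Up to sign, it is the pushout of
$$0\to H^2(|Z|)/H^2(X)\to H^3(X,|Z|)\to H^3(X)\to0$$
along integration over $Z$. This is the Poincaré dual of the description in [Ja, §9].

Restriction $H^3(X,S)\to H^3(X,|Z|)$ is a morphism of extensions. So the pushout of (5.1) along $\langle[Z],\cdot\rangle$ is, up to sign, the restriction of the Abel–Jacobi class to $A_0$.

The Abel–Jacobi map commutes with correspondences. Hence the Abel–Jacobi class of $Z$ is the pullback under $\Theta^*$ of that of $c$, and its restriction to $A_0$ vanishes. The pushout of (5.1) therefore splits. In other words, there is a $G_{K'}$-equivariant map
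$$\psi:A\to\mathbb Q_p(-1)\qquad\text{with}\qquad\psi\circ\partial=\langle[Z],\cdot\rangle.$$

**Step 2: $\psi$ corresponds to $e_a(b)$.** By Theorem D applied to $T_b\to X$, the representation $H^3(X,S)$ is crystalline. So are its subquotients $A$ and $A_0$.

Apply $D_{\rm cris}$ over $K'$, and let $K'_0$ be the maximal unramified subfield of $K'$. We have two maps
$$D_{\rm cris}(\psi),\ e_a(b):\ D_{\rm cris}(A)\longrightarrow K'_0(-1).$$
Both commute with Frobenius, the second by (b). By (3.2) they agree on the image of $\partial$. Their difference therefore factors through
$$D_{\rm cris}(A_0)\subset H^3_{\rm cris}(\overline X)\otimes K'_0.$$

Let $q$ be the order of the residue field of $K'$. By Deligne and Katz–Messing [KM], the eigenvalues of the $q$-power Frobenius on $H^3_{\rm cris}(\overline X)$ have complex absolute value $q^{3/2}$. On $K'_0(-1)$ the eigenvalue is $q$. Hence the difference is zero.

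**Step 3: evaluation on $\widetilde\Omega$.** The quotient $H^3(X,S)/A$ embeds in $H^3(S)\oplus H^1(C)(-1)$. The de Rham realization of the latter has $F^3=0$. The functor $D_{\rm dR}$ is exact on de Rham representations and respects filtrations. So
$$\widetilde\Omega(b)\in F^3D_{\rm dR}(A).$$
The map $D_{\rm dR}(\psi)$ respects filtrations, and $F^3K'(-1)=0$. By Step 2,
$$W_a(b)=e_a(b)\big(\widetilde\Omega(b)\big)=D_{\rm dR}(\psi)\big(\widetilde\Omega(b)\big)=0.\qquad∎$$

## 6. Proof of Theorem 2

Choose $\theta\in\mathcal O_K^\times$ with $\sigma\theta=-\theta$. Then $\theta^2\in\mathbb Z_p$. Since $W_i$ is odd in $t$, the series
$$w_i(u,y)=\theta^{-1}W_i(\theta u,y)$$
has coefficients in $\mathbb Q_p$. It converges on $\mathbb D_0=(p^N\mathbb Z_p)^n$. Put $w_a=\sum a_iw_i$.

**A critical point with $p$-adic coefficients.** Form the determinant (3.4) for the $w_i$ in the variables $(u,y)$, and call it $J_w$. It is a nonzero constant multiple of $J(\theta u,y)$. So $J_w\ne0$ by Proposition 3.3. In particular some $w_{i_0}$ is nonzero.

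A nonzero convergent power series cannot vanish on all of $\mathbb D_0$. Choose $\zeta_0\in\mathbb D_0$ at which $u\,w_{i_0}J_w\neq0$. Define $a^0\in\mathbb Q_p^m$ as follows. Its first $n+1$ entries are the signed maximal minors of the Jacobian of $w_1,\dots,w_{n+1}$ at $\zeta_0$, and its other entries are zero. Then $\zeta_0$ is a nondegenerate critical point of $w_{a^0}$.

**Making the coefficients integral.** By the $p$-adic implicit function theorem, there is an analytic map $a\mapsto\zeta(a)\in\mathbb D_0$, defined near $a^0$ in $\mathbb Q_p^m$, such that
$$\zeta(a^0)=\zeta_0,\qquad dw_a(\zeta(a))=0,\qquad u(\zeta(a))\neq0.$$
Consider the critical value $\Phi(a)=w_a(\zeta(a))$. By the chain rule and criticality,
$$\frac{\partial\Phi}{\partial a_{i_0}}(a^0)=w_{i_0}(\zeta_0)\neq0.$$
So $\Phi\neq0$ on a nonempty open subset of $\mathbb Q_p^m$.

The positive rational numbers are dense in $\mathbb Q_p$, so this subset contains some $a\in\mathbb Q_{>0}^m$. Write $\zeta(a)=(u,y)$, put $b=(\theta u,y)\in\mathbb D$, and clear the denominators of $a$. We obtain
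$$a\in\mathbb Z_{>0}^m,\qquad t(b)\neq0,\qquad dW_a(b)=0,\qquad W_a(b)\neq0.$$
Proposition 5.1 gives a divisor $Z$ on $S=S_{\rho(b)}$, defined over $K$ and homologically trivial on $X$, with $[Z]\neq0$ in $\mathrm{Gr}(X_{\overline{\mathbb Q}_p})$.

**The action of $\sigma$.** The surface $S$ has equation $f_0+\theta^2u^2g_y=0$, so it is defined over $\mathbb Q_p$. Also $\sigma b=\iota b$. The series $\delta_a$ has coefficients in $\mathbb Q_p$, so (3.1) gives
$$\sigma\big(\delta_a(b)\big)=\delta_a(\sigma b)=\delta_a(\iota b)=-\delta_a(b)\qquad\text{in }H^2_{\rm dR}(S_K).$$
The divisor $Z+\sigma Z$ thus has zero de Rham class on $S$. Hence a nonzero multiple of it is algebraically trivial on $S_{\overline K}$, and so also on $X_{\overline K}$. Therefore $[\sigma Z]=-[Z]$.

This proves Theorem 2, and with it Theorem 1. ∎
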